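\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Two closed orbits for degenerate Reeb flows]{Two closed orbits for degenerate Reeb flows on lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D40, 37J46, 58E05}
\keywords{Closed orbits, degenerate Reeb flows, lens spaces, Smith theory}

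\begin{abstract}
We prove that every Reeb flow on the standard lens space $S^{2n-1}/\Z_k$ has at least two simple closed orbits when $k\geq 6n$. No non-degeneracy, convexity, index or pinching condition is imposed. The same holds for every quotient of the sphere whose fundamental group contains a sufficiently small positive rotation, and hence, in each dimension, for asymptotically almost all lens spaces. The main ingredient is a Smith inequality relating different free homotopy classes. It shows that, if there is only one closed orbit, then the action functional is perfect in every non-trivial class.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold of dimension $2n-1\geq 3$. A $1$-form $\alpha$ on $M$ is a contact form if $\alpha\wedge(d\alpha)^{n-1}$ is a volume form, and $\ker\alpha$ is then a contact structure. The Reeb flow of $\alpha$ is generated by the vector field that spans $\ker d\alpha$ and on which $\alpha$ equals one. A closed orbit is simple if it is not a multiple cover of another one. The flow is non-degenerate if no closed orbit, simple or not, has a linearized return map with eigenvalue one.

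The Weinstein conjecture predicts one closed orbit, and the next question is whether there is always a second simple one. In dimension three there is, by a theorem of Cristofaro-Gardiner and Hutchings \cite{CGH}; see also \cite{GHHM}. In higher dimensions there are infinitely many when the symplectic homology of a filling has unbounded Betti numbers \cite{HM,McL}. This says nothing about manifolds that admit flows with finitely many simple closed orbits. The basic examples are the standard sphere and the lens spaces. They carry flows with exactly $n$ such orbits, and $n$ is expected to be the minimum.

For these manifolds and $n\geq 3$, the known lower bounds greater than one all need a hypothesis on the contact form. Abreu, Gutt, Kang and Macarini \cite{AGKM} found two orbits for non-degenerate flows on a large class of manifolds, which includes the finite quotients of the sphere. With further conditions on the indices, non-degenerate flows have $n$ orbits \cite{GGM,DLLW,AM,FZ}. Degenerate flows have been treated under pinching or convexity-type assumptions. In particular, a dynamically convex flow on the sphere has $n$ orbits by \c Cineli, Ginzburg and G\"urel \cite{CGG}, and it has two symmetric ones if it descends to a lens space \cite{ALM}. For an arbitrary contact form only one orbit is known \cite{Rab,ALM}; see the discussion in \cite[Section 1.1]{CGG}. The difficulty is that the iterates of a single degenerate orbit can have local homology of both parities, which can cancel in many ways.

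Our main result gives a second orbit with no hypothesis on the contact form. If a finite group $G\subset U(n)$ acts freely on $S^{2n-1}$, we give $S^{2n-1}/G$ the contact structure induced by the standard one.

\begin{theorem}\label{thm:main}
Let $n\geq 2$ and let $G\subset U(n)$ be a finite group acting freely on $S^{2n-1}$. Suppose that some $g\in G$ has eigenvalues $e^{2\pi i\epsilon_1},\dots,e^{2\pi i\epsilon_n}$ with
\[
0<\epsilon_j\leq \frac1{6n}\qquad\text{for every } j.
\]
Then every Reeb flow on $S^{2n-1}/G$, possibly degenerate, has at least two simple closed orbits.
\end{theorem}

We know of no earlier example of a contact manifold of dimension greater than three that admits flows with finitely many simple closed orbits and on which every flow is known to have two.

\begin{remark}\label{rmk:short}
Theorem \ref{thm:main} falls short of the general conjecture in two ways. It does not cover the sphere itself, or quotients of small order such as $\R P^{2n-1}$, and it gives two orbits rather than $n$. Our main intermediate result, Theorem \ref{thm:perfect}, holds for every non-trivial $G$. The bound on the angles is used only in Proposition \ref{prop:angles}.
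\end{remark}

\subsubsection*{\bf Symmetric star-shaped hypersurfaces}\hfill\\[-2ex]

Reeb flows on $S^{2n-1}/G$ correspond to characteristic flows on $G$-invariant star-shaped hypersurfaces. Taking $g$ to be a scalar gives the following.

\begin{corollary}\label{cor:star}
Let $\Sigma\subset\C^n$ be a smooth compact hypersurface, strictly star-shaped with respect to the origin and invariant under multiplication by $e^{2\pi i/k}$ for some $k\geq 6n$. Then $\Sigma$ carries at least two closed characteristics that are not mapped to each other by the symmetry.
\end{corollary}

The threshold depends only on the dimension, so $\Sigma$ may be arbitrarily far from any circle-invariant or convex hypersurface.

\subsubsection*{\bf Almost all lens spaces}\hfill\\[-2ex]

For $\ell\in((\Z/k)^\times)^n$ let $L_k(\ell)$ be the quotient of $S^{2n-1}$ by the group generated by the diagonal matrix with entries $e^{2\pi i\ell_j/k}$. Let $\phi$ denote Euler's function.

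\begin{corollary}\label{cor:almost}
For each $n\geq2$ there is a constant $c_n$ with the following property. For every $k\geq 2$, and for all weights $\ell$ except a proportion at most $c_n/\phi(k)$ of them, every Reeb flow on $L_k(\ell)$ has at least two simple closed orbits.
\end{corollary}

\subsubsection*{\bf The method}\hfill\\[-2ex]

Suppose that there is only one simple closed orbit. We measure the failure of the action functional to be perfect in a free homotopy class $h$ by a number $\beta^h$. Smith theory shows that $\beta^h$ at action $pt$ is at least the sum of the numbers $\beta^{h'}$ at action $t$ over all $p$-th roots $h'$ of $h$. Since these numbers are bounded, every non-trivial class must be perfect. This gives an exact formula for the degrees of the non-contractible iterates. Applied to the powers of $g$, the formula forces the Floquet multipliers of the lifted orbit to be so close to one that its first iterates have no new resonances. The lifted orbit is then a symplectically degenerate maximum, which is impossible.

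Several ingredients come from earlier work. The sublevel sets we use are of the kind that define the non-linear Maslov index \cite{Giv,GKPS}. The Smith inequality is an analogue for lens spaces of the one behind Shelukhin's theorem on the Hofer--Zehnder conjecture \cite{Sh}, in the finite-dimensional form due to Allais \cite{Al}. The combination of Smith theory with index recurrence is due to \cite{CGG}. The last step uses the theorem of Ginzburg, Hein, Hryniewicz and Macarini \cite{GHHM}, which goes back to Hingston \cite{Hi} and plays the same role in their proof for $S^3$.

\vskip .2cm
\noindent{\bf Organization of the paper.} Section \ref{sec:hom} sets up Morse theory for twisted loops. In Section \ref{sec:perfect} we prove that the non-trivial classes are perfect. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and the corollaries in Section \ref{sec:cor}.

\section{Morse theory for twisted loops}\label{sec:hom}

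We write $\N=\{1,2,\dots\}$, and $\{y\}\in[0,1)$ for the fractional part of $y$. Homology has coefficients in $\F_p$ for a prime $p$ that will be specified when it matters.

\subsection{Indices}

Let $P\in\Sp(2d)$ have $2d_0$ eigenvalues on the unit circle, counted with algebraic multiplicity. Let $e^{2\pi i\vartheta_1},\dots,e^{2\pi i\vartheta_{d_0}}$ be those of the first kind in the sense of Krein, where half of the eigenvalues $\pm1$ are included. We call $\vartheta_i\in\R/\Z$ the \emph{angles} of $P$. The counterclockwise rotation of $\C$ by $2\pi\vartheta$ has angle $\vartheta$, and the angles of $P^j$ are $j\vartheta_i$. Put
\[
\chi(P)=d-d_0+2\sum_{i}\{-\vartheta_i\},\qquad \nu(P)=\#\{i:\vartheta_i=0\},
\]
so that $0\leq\chi\leq\chi+2\nu\leq 2d$.

Let $\Phi$ be a path from the identity to $P$, with mean index $\hat\mu(\Phi)$ and lower semicontinuous Conley--Zehnder index $\mu_-(\Phi)$. We use the following standard facts \cite{Lo,GG}. First,
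\begin{equation}\label{eq:cz}
\mu_-(\Phi)=\hat\mu(\Phi)-d+\chi(P)+\iota(P),\qquad 0\leq \iota(P)\leq 2\nu(P)-\dim\ker(P-I).
\end{equation}
The integer $\iota(P)$ depends only on the unipotent map induced by $P$ on its generalized $1$-eigenspace. It does not change when this map is replaced by a positive power, it is additive under direct sums, and it vanishes for the identity. Second, if $d_0=d$ then $\hat\mu(\Phi)+\chi(P)$ is an even integer.

\subsection{Flows with one closed orbit}\label{sec:one}

A Reeb flow on $S^{2n-1}/G$ lifts to the flow $\varphi^s$ of $\dot z=i\nabla H(z)$ on $\Sigma=H^{-1}(1)$. Here $H$ is $G$-invariant, positively homogeneous of degree two, and smooth and positive away from the origin.

\emph{From now on, until the end of Section \ref{sec:main}, we assume that the flow on $\Sigma/G$ has exactly one simple closed orbit.} Let $x\colon\R\to\Sigma$ be a lift of it, and let $G_x$ be the stabilizer of its image. Every element of $G$ preserves some closed orbit in $\Sigma$ by \cite[Theorem 1.1]{ALM}, so it is conjugate into $G_x$. A finite group is not the union of the conjugates of a proper subgroup. Hence $G=G_x$, and $x$ is the only simple closed orbit in $\Sigma$. Since $G$ acts freely on $x$ by time translations, it is cyclic, say of order $k$. After rescaling $H$, the period of $x$ is one and
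\[
x(s+1/k)=h_0\,x(s)
\]
for a generator $h_0$ of $G$. In this section we allow $k=1$.

Let $\Delta$ be the mean index of $x$. Let $P\in\Sp(2n-2)$ be the linearized return map of the orbit in $\Sigma/G$, so that $P^k$ is that of $x$. Put $\T=\frac1k\N$. The \emph{class} of a time $t\in\T$ is the element $h=h_0^{kt}$, for which $x(s+t)=hx(s)$. We abbreviate $\chi(t)=\chi(P^{kt})$ and $\nu(t)=\nu(P^{kt})$, and call $t$ \emph{degenerate} if $\nu(t)>0$.

If $h\in G$ has eigenvalues $e^{2\pi i\epsilon_j}$ with $\epsilon_j\in(0,1]$, put $\age(h)=\sum_j\epsilon_j$. Thus $\age(1)=n$, and $\age(h)+\age(h^{-1})=n$ for $h\neq1$. For $t$ of class $h$ define
\begin{equation}\label{eq:o}
o(t)=t\Delta-2\age(h)+\chi(t).
\end{equation}

\subsection{Finite-dimensional reduction}

Fix $h\in G$. On the $H^{1/2}$ paths $z\colon\R\to\C^n$ with $z(s+1)=hz(s)$ consider, for $t>0$,
\[
\A_t(z)=\frac12\int_0^1\langle -i\dot z,z\rangle\,ds-t\int_0^1H(z)\,ds .
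\]
Such a path is a sum of modes $z_\lambda e^{2\pi i\lambda s}$ with $hz_\lambda=e^{2\pi i\lambda}z_\lambda$, and the first term of $\A_t$ is $\pi\sum\lambda|z_\lambda|^2$. Non-zero critical points exist exactly when $t\in\T$ has class $h$. They are the positive multiples of the paths $s\mapsto x(ts+s_0)$.

Let $E=E^h_\Lambda$ be the span of the modes with $|\lambda|\leq\Lambda$. Let $r$ be the real dimension of the span of those with $-\Lambda\leq\lambda\leq0$; it is even. \emph{We subtract $r$ from all homological degrees.}

Choose constants with $c\pi|z|^2\leq H(z)\leq C\pi|z|^2$, and a Lipschitz constant $K\geq 2\pi C$ for $\nabla H$. If $2\pi\Lambda>tK$, then $\A_t$ is uniformly convex in the modes $y^+$ with $\lambda>\Lambda$ and uniformly concave in the modes $y^-$ with $\lambda<-\Lambda$. The saddle point reduction of Amann and Zehnder \cite{AZ} is
\[
f_t(\zeta)=\min_{y^+}\max_{y^-}\A_t(\zeta+y^++y^-),\qquad\zeta\in E.
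\]
This function is $C^1$, homogeneous of degree two, and invariant under $G$ and under shifts of $s$. It decreases when $H$ increases, and $\partial_tf_t(\zeta)<0$ for $\zeta\neq0$. Its critical points correspond to those of $\A_t$. It is smooth near the non-zero ones, because the corresponding paths avoid the origin. Put $\Lambda_0=KC/c$, and call $\Lambda$ \emph{admissible} for $t$ if $\Lambda\geq\Lambda_0t$. The reduction is then defined for all times up to $2Ct/c$.

Let $Y=Y^h_\Lambda$ be the quotient by $G$ of the unit sphere of $E$, and put
\[
A_t=\{f_t<0\}\subset Y,\qquad B_s=\Big\{\sum(\lambda-s)|\zeta_\lambda|^2<0\Big\}\subset Y .
\]
The set $B_s$ retracts onto the quotient of the unit sphere of the modes with $\lambda<s$. Comparing $H$ with multiples of $|z|^2$ gives
\begin{equation}\label{eq:sandwich}
B_{ct}\subset A_t\subset B_{Ct}\subset A_{Ct/c}.
\end{equation}

The equation $f_{T(\zeta)}(\zeta)=0$ defines a $C^1$ function $T$ on an open subset of $Y$, and the sets $A_t$ are its sublevel sets. By homogeneity, its critical points are the critical rays of the functions $f_t$. So its critical values are the times $t\in\T$ of class $h$, and each critical level contains exactly one critical circle. Let $C_*(t)$ be the local homology of $T$ at this circle. If $t'<t''$ are regular values, then the inclusion $A_{t'}\subset A_{t''}$ is a homotopy equivalence when there is no critical value between them, and
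\[
H_*(A_{t''},A_{t'})\cong C_*(t)
\]
when $t$ is the only one \cite{Ch}. We write $A_+$ for $A_t$ with $t>0$ small. By \eqref{eq:sandwich} it has the homology of $B_s$ with $s>0$ small, that is, of $S^{r-1}/G$.

\subsection{Local homology}

Let $t=m/k$ have class $h$. The circle $\R/\Z$ acts on $Y$ by shifts, and the critical circle is an orbit whose stabilizer is generated by $1/m$. This generator lifts to the unitary map $(Rz)(s)=h_0^{-1}z(s+1/m)$ of $E$, which satisfies $R^m=I$. A neighborhood of the critical circle is the mapping torus of $R$ on a normal disk $U$. Let $C^0_*(t)$ be the local homology of $T|_U$ at the center, which is an isolated critical point. The Wang sequence gives
\begin{equation}\label{eq:wang}
\dim C_e(t)=b_e+b_{e-1},\qquad\text{where } b_e=\dim\ker\big(I-R\colon C^0_e(t)\to C^0_e(t)\big).
\end{equation}
The next lemma is the Gromoll--Meyer theory \cite{GM1,GM2} in our setting.

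\begin{lemma}\label{lem:local}
Let $t=m/k$.
\begin{itemize}
\item[(i)] The groups $C^0_*(t)$ and $C_*(t)$ are finite-dimensional and do not depend on $\Lambda$. The Hessian of $T|_U$ has nullity $\dim\ker(P^m-I)$ and Morse index $r+o(t)+\iota(P^m)$. In particular, $o(t)\in\Z$ and $C^0_*(t)$ is supported in degrees $[o(t),o(t)+2\nu(t)]$.
\item[(ii)] Let $t'=m'/k$, where $m'$ divides $m$ and $\ker(P^{m'}-I)=\ker(P^m-I)$. Then $C^0_{*+o(t)}(t)\cong C^0_{*+o(t')}(t')$. If $m\equiv m'\pmod 2$, then also $C_{*+o(t)}(t)\cong C_{*+o(t')}(t')$.
\item[(iii)] If $t$ is non-degenerate and the spectrum of $P$ lies on the unit circle, then $C_*(t)\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) When $\Lambda$ increases, the new function $T$ has, near the critical circle, a fiberwise non-degenerate critical point in the additional modes, and the critical value is the old function. The equivariant Morse lemma with parameters shifts the local homology by the dimension of the additional negative modes, which is the change in $r$. These modes form a complex representation, so no sign enters \eqref{eq:wang}.

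Write $h=e^{2\pi iD}$, where $D$ is Hermitian with eigenvalues in $(0,1]$. The substitution $z=e^{2\pi iDs}y$ turns the linearized equation into a periodic one, with fundamental solution
\[
\Gamma(s)=e^{-2\pi iDs}\,d\varphi^{ts}(x(0)).
\]
The map $\Gamma(1)$ is the direct sum of $P^m$ and the identity of the plane spanned by $x(0)$ and $\dot x(0)$. This plane accounts for the radial and shift directions in the kernel of the Hessian of $f_t$, which gives the nullity. The $k$-th iterate of $\Gamma$ is given by the same formula on $[0,k]$, so $\hat\mu(\Gamma)=t\Delta-2\age(h)$.

The Morse index of the reduction differs from $\mu_-(\Gamma)$ by a constant \cite[Chapter 6]{Lo}. If $tH$ is replaced by a small positive multiple of $|z|^2$, then the Morse index is $r$ and $\mu_-=-n$. So the Morse index is $r+n+\mu_-(\Gamma)$, which equals $r+o(t)+\iota(P^m)$ by \eqref{eq:cz}. The remaining assertions follow from \eqref{eq:cz} and \cite{GM1}.

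(ii) Rescaling $s$ identifies the fixed space of $R^{m'}$ with the space $E$ for the class of $t'$ and the cutoff $\Lambda m'/m$. By uniqueness of the saddle point, $f_t$ restricts there to a positive multiple of $f_{t'}$. Under this identification $R$ restricts to the corresponding map for $t'$. The kernel of the Hessian lies in the fixed space, by hypothesis. Thus $T|_U$ is equivariantly the sum of a positive multiple of the function for $t'$ and a non-degenerate quadratic form on the normal space. Since $\iota(P^m)=\iota(P^{m'})$, the first isomorphism follows from (i).

If $m\equiv m'\pmod2$, then $-1$ is not an eigenvalue of $R$ on the normal space. So $R$ preserves the orientation of the negative space of the quadratic form, and \eqref{eq:wang} gives the second isomorphism.

(iii) We must show that the $(-1)$-eigenspace of $R$ in the negative space of the Hessian has even dimension. It is zero if $m$ is odd. If $m$ is even, its dimension is the difference of the Morse indices on the fixed spaces of $R^2$ and $R$. These are the indices for the non-degenerate times $2/k$ and $1/k$. Both have the form $r+\hat\mu(\Gamma)+\chi$, and so both are even.
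\end{proof}

Fix an even integer $L$ divisible by the order of every root of unity in the spectrum of $P$. Lemma \ref{lem:local} and \eqref{eq:wang} show that
\begin{equation}\label{eq:periodic}
C_{*+o(t)}(t)\ \text{ depends only on }\gcd(kt,L),
\end{equation}
and that
\begin{equation}\label{eq:support}
C_*(t)\ \text{ has bounded dimension and is supported in }[t\Delta-2n,\,t\Delta+2n].
\end{equation}

\begin{lemma}\label{lem:lowest}
In each class the following hold.
\begin{itemize}
\item[(i)] $C_0(t)\neq0$ for some $t$.
\item[(ii)] Suppose that $C_e(t)\neq0$ with $e<0$, and that $C_*(t')=0$ for all $t'<t$. Then $C_{e+1}(t')\neq0$ for some $t'>t$.
\end{itemize}
\end{lemma}

\begin{proof}
The pair $(B_s,A_+)$ has the homology of $(S^{r'-1}/G,S^{r-1}/G)$ for some even $r'\geq r$, with $r'>r$ when $s>1$. With our degree convention, this homology vanishes in negative degrees. In degree zero it is one-dimensional for $s>1$, and it is preserved as $s$ increases. By \eqref{eq:sandwich}, $H_0(A_t,A_+)\neq0$ for large $t$, which proves (i). Also by \eqref{eq:sandwich}, a class of degree $e<0$ in $H_*(A_t,A_+)$ vanishes at some later time, which proves (ii).
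\end{proof}

\section{Perfectness of the non-trivial classes}\label{sec:perfect}

In this section $k\geq2$. Given $h\neq1$, we use coefficients in $\F_p$, where $p$ is the smallest prime dividing the order of $h$. A time $t$ of class $h$ is \emph{visible} if $C_*(t)\neq0$.

\begin{theorem}\label{thm:perfect}
Let $h\neq1$, and let $t$ be the $N$-th visible time of class $h$. Then $C_*(t)$ is two-dimensional and lies in degrees $2N-2$ and $2N-1$.
\end{theorem}

In the proof, $p$ is fixed and is used for all classes. Since $p$ divides $k$, the lens space $Y$ has one-dimensional homology in each degree up to its dimension. Its total Betti number is therefore $\dim_\R E$. Moreover, $H_*(B_s)\to H_*(Y)$ is injective. For any class $h$, any $t\notin\T$ and any admissible $\Lambda$, put
\[
\beta^h(t,\Lambda)=\dim\ker\big(H_*(A_t)\to H_*(Y)\big).
\]

\begin{lemma}\label{lem:bounded}
We have $\Delta>0$, and $\beta^h(t,\Lambda)$ is bounded independently of $h$, $t$ and $\Lambda$.
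\end{lemma}

\begin{proof}
Since $B_{ct}\subset A_t$, the homology of $A_t$ is non-zero in arbitrarily high degrees as $t$ grows. By \eqref{eq:support}, $\Delta>0$. Hence only boundedly many times contribute to any given degree, and $\dim H_e(A_t)$ is bounded uniformly in $e$, $t$ and $\Lambda$.

If $e>t\Delta+2n$, then $H_e(A_t)=0$. If $e<t\Delta-2n-1$, then $C_{e+1}(t')=0$ for all $t'>t$. So $H_e(A_t)$ injects into $H_e(A_{t''})$ for a regular value $t''$ slightly greater than $Ct/c$. By \eqref{eq:sandwich} it injects into $H_e(B_{Ct})$, and hence into $H_e(Y)$. Thus the kernel is confined to boundedly many degrees.
\end{proof}

\begin{lemma}\label{lem:smith}
If $t$ is irrational and $\Lambda$ is admissible for $t$, then for every $h\in G$
\[
\beta^h(pt,p\Lambda)\ \geq\sum_{h'^p=h}\beta^{h'}(t,\Lambda).
\]
\end{lemma}

\begin{proof}
We may assume that $h$ is a $p$-th power. The shift by $1/p$ generates an action of $\Z_p$ on $Y=Y^h_{p\Lambda}$, because the shift by one is multiplication by $h$. A point $[z]$ is fixed if and only if $z(s+1/p)=h'z(s)$ for some $h'\in G$. As $G$ acts freely, $h'$ is unique and $h'^p=h$. After rescaling $s$, the fixed set is the disjoint union of the spaces $Y^{h'}_\Lambda$, and $f_{pt}$ restricts on each of them to $pf_t$.

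On each common eigenline of $G$, the eigenvalues of the $p$ elements $h'$ run through all $p$-th roots of the eigenvalue of $h$. Hence $E^h_{p\Lambda}=\bigoplus_{h'}E^{h'}_\Lambda$, and the total Betti number of $Y$ equals that of its fixed set. The exact sequence of the pair gives
\[
2\beta^h(pt,p\Lambda)=\dim H_*(A_{pt})+\dim H_*(Y,A_{pt})-\dim H_*(Y),
\]
and similarly for each $h'$. Since $t$ and $pt$ are regular values, we may replace the sublevel sets by their closures. The Smith inequality \cite[Chapter III]{Br} says that the total Betti number of a pair is at least that of its fixed pair. Applying it to the first two terms proves the lemma.
\end{proof}

\begin{lemma}\label{lem:windows}
Suppose that $p$ divides the order of $h$. Then there are arbitrarily long intervals $J\subset(0,\infty)$, each with a cutoff $\Lambda$ admissible on $J$, such that $\beta^h(t,\Lambda)=0$ for all $t\in J\setminus\T$.
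\end{lemma}

\begin{proof}
Let $Q$ be the largest power of $p$ dividing $k$. The $Q$-th powers in $G$ form the subgroup $G'$ of elements of order prime to $p$, so $h\notin G'$. For irrational $t\in(1,Q)$ and $w\in G$, put $\beta^{w}_j(t)=\beta^{w}(Q^jt,Q^{j+1}\Lambda_0)$. Iterating Lemma \ref{lem:smith} gives $\sum_{w\in G'}\beta^w_{j+1}\geq\sum_{w\in G}\beta^w_j$. Therefore
\[
\sum_{w\in G}\beta^w_{j+1}(t)\ \geq\ \sum_{w\in G}\beta^w_{j}(t)+\beta^h_{j+1}(t).
\]
By Lemma \ref{lem:bounded}, $\sum_j\beta^h_j(t)$ is bounded uniformly in $t$. Hence $\int_1^Q\beta^h_j(t)\,dt\to0$ as $j\to\infty$. In other words, the proportion of $[Q^j,Q^{j+1}]$ on which $\beta^h(\cdot,Q^{j+1}\Lambda_0)\neq0$ tends to zero. This function is constant between consecutive points of $\T$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perfect}]
We first work in an interval $J$ given by Lemma \ref{lem:windows}. For regular $t\in J$, the restriction $H^*(Y)\to H^*(A_t)$ is onto. Let $I_t$ be its kernel. If $t$ is the only critical value between the regular values $t'<t''$ in $J$, then the dual of $C_*(t)$ is $I_{t'}/I_{t''}$, as a module over $H^*(Y)$.

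Let $u$ be a generator of the second cohomology group of the lens space $Y$. Multiplication by $u$ maps each degree onto the degree two higher. On the other hand, $u$ vanishes near the critical circle, so $uI_{t'}\subset I_{t''}$. Hence $I_{t'}/I_{t''}$ contains at most the lowest even class and the lowest odd class of $I_{t'}$. By \eqref{eq:wang}, if $t$ is visible then $C_*(t)$ is two-dimensional and lies in consecutive degrees $e$ and $e+1$. Then $I_{t''}$ consists of all classes of degree at least $e+2$. So the next visible time in $J$ has degrees $e+2$ and $e+3$.

Next we transfer this to all times. Fix $t_{\max}>0$. Let $\tau$ be a positive multiple of $L$ for which all the numbers $k\tau\vartheta_i$ are close to zero in $\R/\Z$, where $\vartheta_i$ are the angles of $P$. For rational $\vartheta_i$ they are then zero. If they are close enough to zero, then $\chi(t+\tau)-\chi(t)$ is the same for all $t\in\T$ with $t\leq t_{\max}$. By \eqref{eq:periodic}, $C_*(t+\tau)$ is then $C_*(t)$ with a shift of degree independent of $t\leq t_{\max}$. Such $\tau$ occur with bounded gaps, since they are return times of a rotation of a torus. So we can arrange that $[\tau,\tau+t_{\max}]$ lies in an interval $J$ as above.

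As $t_{\max}$ is arbitrary, there is an integer $e$ such that the $N$-th visible time has degrees $e+2N-2$ and $e+2N-1$ for every $N$. Lemma \ref{lem:lowest}(i) gives $e\leq0$, and Lemma \ref{lem:lowest}(ii) excludes $e<0$.
\end{proof}

For a visible time $t$, let $o(t)+\kappa(t)$ be the lowest degree of $C_*(t)$. By Lemma \ref{lem:local}(i) and \eqref{eq:wang}, $\kappa(t)$ is an integer in $[0,2\nu(t)]$. By \eqref{eq:o}, Theorem \ref{thm:perfect} says that the $N$-th visible time $t$ of class $h\neq1$ satisfies
\begin{equation}\label{eq:master}
\chi(t)+\kappa(t)=2\age(h)+2(N-1)-t\Delta .
\end{equation}

\begin{lemma}\label{lem:middle}
Let $h\neq1$.
\begin{itemize}
\item[(i)] The set of visible times of class $h$ is $L$-periodic, with $L\Delta/2$ elements in each period. The function $\chi+\kappa$ is $L$-periodic on this set.
\item[(ii)] If all angles of $P$ are rational, then $\kappa(t)=\nu(t)$ for every visible time of class $h$.
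\end{itemize}
\end{lemma}

\begin{proof}
The set is periodic by \eqref{eq:periodic}, and it is non-empty by Lemma \ref{lem:lowest}(i). The left side of \eqref{eq:master} is bounded. This determines the number of elements in a period, and then the right side is periodic. This proves (i).

For (ii) we may assume that $t<L$. The classes $h$ and $h^{-1}$ use the same prime. By \eqref{eq:periodic}, the map $t\mapsto L-t$ is a bijection between their visible times in $(0,L)$, and it preserves $\kappa$. It sends the $N$-th time to the $(L\Delta/2+1-N)$-th time. Since the angles are rational,
\[
\chi(t)+\chi(L-t)=2(n-1)-2\nu(t).
\]
Adding \eqref{eq:master} for $t$ and for $L-t$ gives $2(n-1)-2\nu(t)+2\kappa(t)=2n-2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

There is at least one closed orbit by \cite{Rab}. We assume that there is exactly one simple closed orbit, as in Section \ref{sec:one}, and derive a contradiction. Put
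\[
a=\age(g)\leq\frac16,\qquad b_0=\lfloor 5n/3\rfloor .
\]
The hypothesis on $g$ implies that $g^b\neq1$ and $\age(g^b)=ba$ for $1\leq b<6n$.

\subsection{The Floquet multipliers}

\begin{proposition}\label{prop:angles}
The spectrum of $P^k$ lies on the unit circle. Its angles are $-\gamma_1,\dots,-\gamma_{n-1}$, for real numbers $\gamma_i$ such that
\[
|\gamma_i|<\frac1{b_0}\qquad\text{and}\qquad \frac53<\Delta=2-2\sum_i\gamma_i\leq2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the first visible time.} Let $t_1$ be the first visible time of class $g$. By \eqref{eq:master},
\[
\chi(t_1)+\kappa(t_1)=2a-t_1\Delta<\frac13 .
\]
So the spectrum of $P$ lies on the unit circle. Let $\vartheta_1,\dots,\vartheta_{n-1}$ be its angles. By Lemma \ref{lem:middle}(i), $2\{-k(t_1+jL)\vartheta_i\}<1/3$ for all $j\geq0$. This is impossible for irrational $\vartheta_i$, so all angles are rational. Thus $\kappa=\nu$ by Lemma \ref{lem:middle}(ii), and $t_1$ is non-degenerate. From now on every non-degenerate time of non-trivial class is visible, by Lemma \ref{lem:local}(iii). Put
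\[
\delta_i=\{-kt_1\vartheta_i\}>0,\qquad \sigma=\sum_i\delta_i=a-\frac{t_1\Delta}2<\frac16 .
\]

\emph{Step 2: the mean index.} The times of class $g$ have the form $t_1+j$ with $j\in\Z$. Such a time is degenerate if and only if $jk\vartheta_i\equiv\delta_i\pmod\Z$ for some $i$. If this congruence has a solution, then the order of $k\vartheta_i$ in $\R/\Z$ is at least $1/\delta_i$, so the solutions have density at most $\delta_i$. The visible times therefore have density between $1-\sigma$ and $1$. By Lemma \ref{lem:middle}(i),
\[
\frac53<2-2\sigma\leq\Delta\leq2 .
\]

\emph{Step 3: the second visible time.} Let $t_1+j$ be the second visible time of class $g$. For this time the right side of \eqref{eq:master} is $2\sigma+2-j\Delta$, which is negative for $j\geq2$. So $j=1$, and $\chi+\nu\leq4\sigma<1$ at $t_1+1$. Hence $t_1+1$ is non-degenerate. Put
\[
\delta_i'=\{-k(t_1+1)\vartheta_i\}>0,\qquad \sigma'=\sum_i\delta'_i=\sigma+1-\frac\Delta2<\frac13,\qquad \gamma_i=\delta'_i-\delta_i .
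\]
Then $P^k$ has angles $-\gamma_i$, and $\Delta=2-2\sum\gamma_i$. It remains to bound $|\gamma_i|$. For this we use the times $bt_1+j$, which have class $g^b$ and angles $-(b\delta_i+j\gamma_i)$.

\emph{Step 4: the bound $\delta_i<1/(5n)$.} The number of $b\in[1,6n-1]$ for which some $b\delta_i$ is an integer is at most $(6n-1)\sigma<n$. So $bt_1$ is non-degenerate for some $b\in[5n,6n-1]$. Say it is the $N$-th visible time of its class. Then \eqref{eq:master} reads
\[
2\sum_i\{b\delta_i\}=2b\sigma+2(N-1),
\]
that is, $\sum_i\lfloor b\delta_i\rfloor+N-1=0$. Hence $b\delta_i<1$ for every $i$.

\emph{Step 5: the bound on $\gamma_i$.} Let $b\leq5n$ be such that $b(t_1+1)$ is non-degenerate, and say it is the $N$-th visible time of its class. Now \eqref{eq:master} reads
\[
2\sum_i\{b\delta'_i\}=2b\sigma'-2b+2(N-1),\qquad\text{that is,}\qquad N=b+1-\sum_i\lfloor b\delta'_i\rfloor .
\]
So at least $\sum_i\lfloor b\delta_i'\rfloor$ of the $b+1$ times $bt_1+j$, with $0\leq j\leq b$, are not visible. These times are degenerate. For fixed $i$, the numbers $b\delta_i+j\gamma_i$ run monotonically from $b\delta_i\in(0,1)$ to $b\delta_i'>0$, so at most $\lfloor b\delta_i'\rfloor$ of them are integers. Equality must therefore hold for every $i$. In particular,
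\begin{equation}\label{eq:hit}
b\delta_i'>1\quad\Longrightarrow\quad \gamma_i>0\ \text{ and }\ 1-b\delta_i\in\gamma_i\Z .
\end{equation}

The number of $b\leq5n$ for which $b(t_1+1)$ is degenerate is at most $5n\sigma'<5n/3$. The interval $[b_0,5n]$ contains at least $5n/3$ disjoint pairs of consecutive integers. So there is a pair $b,b+1$ in this interval to which the preceding paragraph applies. If $b\delta'_i<1$, then $|\gamma_i|<\max(\delta_i,\delta_i')<1/b_0$. Otherwise, \eqref{eq:hit} for $b$ and $b+1$ gives $\delta_i\in\gamma_i\Z$, and so $0<\gamma_i\leq\delta_i<1/b_0$.
\end{proof}

\subsection{The contractible iterates}

We now forget the symmetry and apply Section \ref{sec:hom} to the same $H$ with the trivial group. The times are now the positive integers, and the return map is $P^k$.

\begin{proposition}\label{prop:top}
We have $\Delta=2$, the map $P^k$ is unipotent, and $C^0_{o(1)+2n-2}(1)\neq0$.
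\end{proposition}

\begin{proof}
Let $n_-$ be the number of negative $\gamma_i$. For $1\leq j\leq b_0$ we have $|j\gamma_i|<1$, so $\ker(P^{kj}-I)=\ker(P^k-I)$ and
\[
o(j)=j\Delta-2n+2\sum_i\{j\gamma_i\}=2j-2n+2n_- .
\]
By Lemma \ref{lem:local}(ii), $C^0_*(j)$ is $C^0_*(1)$ shifted up by $2(j-1)$ for these $j$. For $j>b_0$ we have $o(j)\geq j\Delta-2n>25n/9-2n>0$, so $C_*(j)$ lies in positive degrees.

By Lemma \ref{lem:lowest}(i) and \eqref{eq:wang}, it follows that $C^0_*(1)\neq0$ and that its lowest degree $e$ satisfies $e\leq0$. For $j=1$ the map $R$ is the identity, so $C_e(1)\neq0$. If $e<0$, then $C_{e+1}(j)=0$ for all $j\geq2$, which contradicts Lemma \ref{lem:lowest}(ii). So $e=0$, and Lemma \ref{lem:local}(i) gives
\[
0\leq o(1)+2\nu(1)=2\big(n_-+\nu(1)-(n-1)\big).
\]
Thus no $\gamma_i$ is positive. Since $\sum\gamma_i=1-\Delta/2\geq0$, they all vanish. Hence $\Delta=2$, the map $P^k$ is unipotent, and $o(1)=2-2n$.
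\end{proof}

\subsection{The symplectically degenerate maximum}

An isolated closed Reeb orbit with mean index $\Delta$, in a manifold of dimension $2n-1$, is a \emph{symplectically degenerate maximum} if the local Floer homology of its return map is non-zero in degree $\Delta+n-1$. We use the following result; see also \cite{GG}.

\begin{theorem}[\cite{GHHM}]\label{thm:sdm}
If a simple isolated closed Reeb orbit on a star-shaped hypersurface in $\C^n$ is a symplectically degenerate maximum, then the Reeb flow has infinitely many simple closed orbits.
\end{theorem}

Since $x$ is the only simple closed orbit in $\Sigma$, the next lemma contradicts Theorem \ref{thm:sdm} and completes the proof of Theorem \ref{thm:main}. It translates Proposition \ref{prop:top} into the language of return maps.

\begin{lemma}
The orbit $x$ is a symplectically degenerate maximum.
\end{lemma}

\begin{proof}
Let $\alpha$ be the contact form on $\Sigma$. Choose a local section $\Pi$ through $x(0)$ with coordinates $(v,w)$ in which $\alpha|_\Pi=w\,dv$ and the unipotent map $P^k$ is close to the identity. Let $(v,w)\mapsto(v',w')$ be the return map and let $\tau$ be the return time. Then
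\[
F(v',w)=\tau-w\cdot(v'-v)
\]
is a generating function of the return map. Its Hessian at the origin has nullity $\dim\ker(P^k-I)$ and Morse index $\iota(P^k)$. The local Floer homology in degree $\Delta+n-1$ is the local homology of $F$ in degree $2n-2$; see \cite[Section 3]{Gi}. By Lemma \ref{lem:local}(i) and Proposition \ref{prop:top}, it suffices to show that $F$ and $T|_U$ have the same local homology when degrees are counted from their respective Morse indices.

Choose functions $\psi_1,\dots,\psi_{2n-2}$ on $\Sigma$, supported in a flow box along $x$ away from $\Pi$, whose integrals along the orbit segments from $\Pi$ to $\Pi$ are local coordinates on $\Pi$. For small $\xi\in\R^{2n-2}$, consider the contact form $\alpha_\xi=\alpha/(1+\sum\xi_j\psi_j)$. It corresponds to the Hamiltonian $(1+\sum\xi_j\psi_j)H$, with the $\psi_j$ extended homogeneously of degree zero. This gives unfoldings $F_\xi$ and $T_\xi|_U$.

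In both unfoldings, the critical points correspond to the closed orbits $y$ of $\alpha_\xi$ near $x$ with period near one. The critical value is $\int_y\alpha_\xi$. By the first variation formula, the derivative with respect to $\xi$ at the critical point is $\int_y\partial_\xi\alpha_\xi$. At $\xi=0$ the kernel of either Hessian is identified with $\ker(P^k-I)$. On this kernel, the differentials of the $\xi$-derivatives are those of the functions $-\int\psi_j$, and they span the dual space.

Thus the two unfoldings are generating families of the same Legendrian germ in $J^1\R^{2n-2}$. Such families are stably equivalent \cite[Sections 19--20]{AGV}. In particular, $F$ and $T|_U$ agree up to a change of coordinates after non-degenerate quadratic forms are added to them. This gives the required isomorphism.
\end{proof}

\section{Proof of Corollaries \ref{cor:star} and \ref{cor:almost}}\label{sec:cor}

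For Corollary \ref{cor:star}, apply Theorem \ref{thm:main} to the group generated by $g=e^{2\pi i/k}I$, and lift the two orbits to $\Sigma$.

For Corollary \ref{cor:almost}, choose a continuous function $\psi_0\geq0$ on $\R^n/\Z^n$ with integral one and support in $(0,1/(6n))^n$. Choose a real trigonometric polynomial $\psi$ with $|\psi-\psi_0|<1/3$, and let $\Omega\subset\Z^n$ be the finite set of its non-zero frequencies.

Suppose that $\omega\cdot\ell\not\equiv0\pmod k$ for all $\omega\in\Omega$. Then the average of $\psi$ over the points $b\ell/k$, with $b\in\Z/k$, equals $\int\psi>2/3$. So $\psi_0$ is positive at one of these points, and Theorem \ref{thm:main} applies to $L_k(\ell)$.

Finally, fix $\omega\in\Omega$ and an index $j$ with $\omega_j\neq0$. Once the other weights are given, the congruence $\omega\cdot\ell\equiv0\pmod k$ has at most $|\omega_j|$ solutions $\ell_j$. Hence the corollary holds with $c_n=\sum_{\omega\in\Omega}\max_j|\omega_j|$. \qed

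\end{document}
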